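\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\title[Gauss degrees on very general abelian varieties]{Gauss degrees and Euler characteristics on very general abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\gdeg}{gdeg}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\trdeg}{tr.deg}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
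\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{remark}[subsubsection]{Remark}

\begin{document}

\begin{abstract}
We prove that every proper positive-dimensional subvariety of a very general abelian variety of dimension $g$ has Gauss degree at least $\sqrt{g\,2^{g-2}}$. The same exponential bound follows for the Euler characteristic of any simple perverse sheaf that is neither a skyscraper nor a local system. We replace the subvariety by a polar curve and degenerate the abelian variety one dimension at a time. The genus of the polar curve is not under control, but the degree of the ratio of two generic $1$-forms on it is, and this degree is superadditive over the dual graph. A maximum principle on the graph then forces exponential growth.
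\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Gauss maps on abelian varieties}

Let $A$ be a complex abelian variety of dimension $g$, and let $\Omega$ be its space of holomorphic $1$-forms. An irreducible closed subvariety $X\subseteq A$ has a conormal variety
\[\Lambda_X\subset T^*A=A\times\Omega,\]
the closure of the conormal bundle of its smooth locus. The projection $\Lambda_X\to\Omega$ is the {\em Gauss map}. Its degree $\gdeg(X)$, taken to be $0$ if the map is not dominant, counts the zeros of a general $1$-form on the smooth locus of $X$. For smooth $X$, it is the absolute value of the topological Euler characteristic.

Franecki and Kapranov \cite{FK} showed that Gauss degrees govern all Euler characteristics on $A$: a perverse sheaf $P$ with characteristic cycle $\sum n_X\Lambda_X$ has $n_X\geq 0$ and
\begin{equation}\label{e:index}
\chi(A,P)=\sum_X n_X\gdeg(X).
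\end{equation}
In the Tannakian formalism of Kr\"amer and Weissauer \cite{KW:vanishing}, this number is the dimension of the representation attached to $P$. Gauss degrees therefore enter the big monodromy theorems of Lawrence--Sawin \cite{LS} and Jav\-an\-pey\-kar--Kr\"amer--Lehn--Maculan \cite{JKLM}. They have also been applied to the Schottky problem by Codogni--Grushevsky--Sernesi \cite{CGS} and Codogni--Kr\"amer \cite{CK}.

It is natural to ask how small these numbers can be. A curve of genus $g$ has Gauss degree $2g-2$ in its Jacobian, so a strong lower bound requires a hypothesis on $A$. On a very general principally polarized abelian variety, the theta divisor has Gauss degree $g!$, and its Tannakian group was determined in \cite{KW:theta}. Much less is known about other subvarieties. For curves, the question contains the classical problem of bounding the genus from below. There, Pirola \cite{Pirola:AJ} proved that the genus exceeds $g(g-1)/2$ when $g\geq 4$; see \cite{CM} for a survey and for questions about the rate of growth. Engel and Schreieder \cite{ES}, following their work with de Gaay Fortman \cite{EGFS}, recently found an exponential lower bound for the degree of a curve with respect to the polarization, and Alvarado \cite{Alvarado} discusses its relation to the genus. Such a bound does not control Gauss degrees: multiplication by an integer can make the degree of a subvariety arbitrarily large without increasing its Gauss degree.

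In this paper, we give an exponential lower bound that holds in every dimension and with arbitrary singularities. We first state it and its consequences, and then describe the results on curves and their degenerations from which it is deduced.

\subsection{Gauss degrees and Euler characteristics}

We call a complex abelian variety of dimension $g$ {\em very general} if it is isogenous to a principally polarized abelian variety whose field of moduli has transcendence degree $g(g+1)/2$ over $\Q$. For each polarization type, this excludes only countably many hypersurfaces of the moduli space.

\begin{theorem}[Section~\ref{s:gauss}]\label{t:main}
Let $A$ be a very general abelian variety of dimension $g\geq 2$, and let $X\subset A$ be an irreducible closed subvariety with $0<\dim X<g$. Then
\[\gdeg(X)\geq\sqrt{g\,2^{g-2}}.\]
\end{theorem}

\begin{corollary}[Section~\ref{s:euler}]\label{c:main}
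Let $A$ be a very general abelian variety of dimension $g\geq 2$, and put $N_g=\sqrt{g\,2^{g-2}}$.
\begin{enumerate}
\item A simple perverse sheaf $P$ of $\C$-vector spaces on $A$ is a skyscraper sheaf, is a shifted local system of rank one, or satisfies $\chi(A,P)\geq N_g$.
\item Every irreducible representation of the Tannakian group of a perverse sheaf on $A$ has dimension $1$ or at least $N_g$. In particular, for $g\geq 15$ this group is never an exceptional simple group.
\item Let $Y$ be a smooth connected projective variety of positive dimension with a finite morphism to $A$ that is not \'etale. Then $|\chi_{\mathrm{top}}(Y)|\geq N_g$.
\item If $g\geq 3$, every smooth projective surface $S$ with a morphism to $A$ whose image is a surface has $\chi(\cO_S)\geq N_g/12$.
\end{enumerate}
\end{corollary}

Part (4) may be compared with the Castelnuovo--de Franchis inequality and its generalization by Pareschi--Popa \cite{PP}, which hold on arbitrary abelian varieties and are linear in $g$.

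\subsection{Curves and pencils of $1$-forms}

A pencil of $1$-forms, spanned by $\alpha$ and $\alpha'$, is a line in $\P(\Omega)$. Its preimage under the Gauss map is a {\em polar curve} $f\colon T\to X$. We have no bound for the genus of $T$, because $f^*\alpha$ and $f^*\alpha'$ may have many common zeros. However, the ratio $f^*\alpha/f^*\alpha'$ is the Gauss map itself, so its degree
\[d(T)=\deg\left(f^*\alpha/f^*\alpha'\right)\]
is at most $\gdeg(X)$. We will bound $d(T)$ for all curves. For the induction, we work with extensions of an abelian variety by a torus, and we take the moduli and the pencil to be generic in the sense of Definition~\ref{d:generic}. The curve is allowed to depend on the pencil.

\begin{theorem}[Theorem~\ref{t:marked}]\label{t:curves}
Let $G$ be a generic semiabelian variety of dimension $g\geq 2$, equipped with a generic pencil, whose abelian quotient $B$ has dimension $n\geq 2$. Every curve $T$ in $G$ that is not contracted in $B$ satisfies
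\[d(T)\geq\sqrt{g\,2^{n-2}}.\]
\end{theorem}

\subsection{Degenerations and dual graphs}

We degenerate $B$ so that its toric rank becomes one. The use of degenerations to study curves on general abelian varieties goes back to Pirola \cite{Pirola:Kummer} and Bardelli--Pirola \cite{BP}. Our tools are Raynaud's uniformization \cite{BL:degenerating,FC} and the slope formula on the skeleton of a curve \cite{BPR}.

The limit of $G$ is again generic, with abelian quotient $B'$ of dimension $n-1$. The limit of $T$ has components $T_v$, and $d(T)\geq\sum_v d(T_v)$ (Proposition~\ref{p:superadditive}). This is analogous to the semicontinuity of Gauss degrees in \cite{CK}. If two components survive in $B'$ at every step, then we are done. But often only one survives, and so we track a second quantity.

The extension classes of $G$ generate a subgroup of $B$, and we count the points of $T$ lying over one of its cosets. The dual graph maps to a circle, and the marked points lie over different points of that circle. Unless a marked point already lies on a surviving component, the maximum principle lets us move it both upwards and downwards until it reaches one. In this way, the number of marked points nearly doubles, with the loss bounded by the number of surviving components (Proposition~\ref{p:doubling}). In the end, we show that a curve with $e$ marked points has $d(T)\geq\sqrt{2ge}$ (Proposition~\ref{p:terminal}).

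All fields below have characteristic zero.

\part{Curves in semiabelian varieties}

\section{Generic semiabelian varieties}

\subsection{Definitions}

Let $K$ be an algebraically closed field. A semiabelian variety of {\em type $(r,n)$} over $K$ is an extension
\[1\to\Gm^r\to G\to B\to 0\]
where $B$ is a principally polarized abelian variety of dimension $n$. Through the polarization, it is classified by points $\beta_1,\dots,\beta_r\in B(K)$. We write $\Pi_G\subset B(K)$ for the subgroup that they generate, and $K_G\subset K$ for the algebraic closure of the field of moduli of $(B,\beta_1,\dots,\beta_r)$. Then $G$ descends to $K_G$, and so does its space of invariant $1$-forms $(\Lie G)^\vee$.

\begin{definition}\label{d:generic}
We say that $G$ is {\em generic} if
\[\trdeg_{\Q}K_G=\frac{n(n+1)}{2}+rn.\]
A {\em generic pencil} on $G$ is a pair of invariant $1$-forms $\alpha,\alpha'$ whose $2(r+n)$ coordinates, in a basis defined over $K_G$, are algebraically independent over $K_G$.
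\end{definition}

Both conditions are unaffected by enlarging $K$. If $G$ is generic and $n\geq 1$, then $B$ is simple and $\beta_1,\dots,\beta_r$ are linearly independent over $\Z$.

\begin{remark}\label{r:unique}
The triples $(G,\alpha,\alpha')$ of type $(r,n)$ form an irreducible moduli stack over $\Q$, and the generic triples are its geometric generic points. Hence any two generic triples of the same type become isomorphic after their fields of definition are embedded suitably in a common algebraically closed field.
\end{remark}

\subsection{Curves and pencils}

Fix a generic triple $(G,\alpha,\alpha')$ over $K$.

\begin{definition}
A {\em curve in $G$} is a smooth connected projective curve $T$ with a nonconstant rational map $f\colon T\dashrightarrow G$. The composite map to $B$ extends to a morphism $\bar f\colon T\to B$. The curve is {\em essential} if $\bar f$ is nonconstant.
\end{definition}

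Let $H\subseteq G$ be the connected subgroup generated by differences of points in the image of $f$.

\begin{lemma}\label{l:subgroup}
The forms $f^*\alpha$ and $f^*\alpha'$ are nonzero. The rational function
\[\gamma=f^*\alpha/f^*\alpha'\]
is nonconstant if and only if $\dim H\geq 2$.
\end{lemma}

\begin{proof}
An invariant form pulls back to zero on $T$ exactly when it vanishes on $\Lie H$, since the sum map from a large power of $T$ dominates a coset of $H$. The torsion points of $H$ are dense in $H$ and are defined over $K_G$, so $H$ is defined over $K_G$. Therefore the restrictions of $\alpha$ and $\alpha'$ to $\Lie H$ have algebraically independent coordinates. They are nonzero, and they are linearly independent precisely when $\dim H\geq 2$.
\end{proof}

\begin{definition}
The {\em pencil degree} of $T$ is $d(T)=\deg\gamma$, where a constant function has degree $0$.
\end{definition}

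Let $x\in T(K)$. After trivializing the torsor $G\to B$ near $\bar f(x)$, we may write $f=(\bar f,u_1,\dots,u_r)$ for rational functions $u_i$. The vector
\[\ord_xf=(\ord_xu_1,\dots,\ord_xu_r)\in\Z^r\]
does not depend on the trivialization. We regard $\Z^r$ as a lattice in $\Lie\Gm^r$.

\begin{lemma}\label{l:orders}
\ \begin{enumerate}
\item If $m=\ord_xf$ is nonzero, then $\gamma(x)=\langle\alpha,m\rangle/\langle\alpha',m\rangle$. In particular, $\gamma(x)$ depends only on the line spanned by $m$.
\item If $T$ is not essential, then $\sum_x\ord_xf=0$. If, moreover, two of the vectors $\ord_xf$ are linearly independent, then $d(T)\geq 1$.
\end{enumerate}
\end{lemma}

\begin{proof}
In a local coordinate $z$ at $x$, the map $f$ is the product of $z^m$ and a map that is regular at $x$. So $f^*\alpha$ and $f^*\alpha'$ have simple poles with residues $\langle\alpha,m\rangle$ and $\langle\alpha',m\rangle$, which are nonzero by genericity. This proves (1).

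If $T$ is not essential, then $f$ is given globally by $r$ rational functions, whose divisors have degree zero. The group $H$ is then a subtorus whose cocharacter lattice contains every $\ord_xf$. Now apply Lemma~\ref{l:subgroup}.
\end{proof}

\subsection{Degeneration}

Let $L$ be an algebraically closed field, complete for a nontrivial real valuation, with valuation ring $\cO$ and residue field $k$. Let $\cG$ be an extension of an abelian $\cO$-scheme $\cB$ by $\Gm^{r+1}$. Taking valuations of the toric coordinates in formal local trivializations defines a map
\[\trop\colon\cG_L^{\an}\to\R^{r+1},\]
which is a homomorphism on $L$-points. Its last coordinate is the {\em height} $h$. Put $E=\cG_L/\Gm^r$, where $\Gm^r$ is embedded as the first $r$ factors. The height factors through $E^{\an}$. We write
\[\rho\colon E(L)\to\cB(L)=\cB(\cO)\to\cB(k)\]
for the reduction homomorphism.

\begin{proposition}\label{p:degeneration}
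Let $(G,\alpha,\alpha')$ be a generic triple of type $(r,n)$ over $K$, with $n\geq 1$. There are an extension $L$ of $K$ and a scheme $\cG$ as above, a point $q\in\cG(L)$, and compatible isomorphisms
\[G_L^{\an}\cong\cG_L^{\an}/q^{\Z},\qquad B_L^{\an}\cong E^{\an}/q^{\Z}\]
with the following properties:
\begin{enumerate}
\item the forms $\alpha,\alpha'$ extend to $\cG$, and together with the special fiber $G'$ they give a generic triple of type $(r+1,n-1)$, whose abelian quotient and extension classes we denote by $B'$ and $\beta'_1,\dots,\beta'_{r+1}$;
\item the coordinates of $Q=\trop(q)=(Q_1,\dots,Q_{r+1})$ are linearly independent over $\Q$;
\item $\rho(q)=\beta'_{r+1}$, and for $i\leq r$ one of $\pm\beta_i$ lifts to a point $\tilde\beta_i\in E(L)$ with $h(\tilde\beta_i)=Q_i$ and $\rho(\tilde\beta_i)=\beta'_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
We construct a degenerating triple and then check that it is generic. Begin with a generic $G'$ of type $(r+1,n-1)$ over an algebraically closed field $k_0$. Choose real numbers $Q_1,\dots,Q_{r+1}$ that are linearly independent over $\Q$. Let $L_0$ be the completed algebraic closure of $k_0(t_1,\dots,t_{r+1})$ for the valuation that is trivial on $k_0$ and sends $t_i$ to $Q_i$. Its residue field is $k_0$. Let $\cG$ be the base change of $G'$ to the valuation ring of $L_0$.

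Write $\cP^\times$ for the Poincar\'e torsor on $B'\times B'$, and $b=\beta'_{r+1}$. A point $q\in\cG(L_0)$ above $b$ is a tuple $(\tau_1,\dots,\tau_{r+1})$ with $\tau_i\in\cP^\times_{b,\beta'_i}(L_0)$. Choose one with $\trop(q)=Q$. For the appropriate sign of $Q_{r+1}$, the quotient $E^{\an}/q^\Z$ is the analytification of a principally polarized abelian variety $B_0$ of dimension $n$; see \cite{BL:degenerating} or \cite[Chapter~III]{FC}. The quotient $\cG_{L_0}^{\an}/q^\Z$ is an extension of it by $\Gm^r$, and it comes from a semiabelian variety $G_0$ by GAGA.

The $i$th factor of this extension is obtained by pulling back to $E$ the torsor on $B'$ with class $\beta'_i$, and descending it by means of $\tau_i$. By the uniformization of the dual abelian variety \cite[Section~6]{BL:degenerating}, its class is, up to sign, the image in $B_0$ of
\[\tau_i\in\cP^\times_{b,\beta'_i}(L_0)=\cP^\times_{\beta'_i,b}(L_0)\subset E(L_0).\]
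This point is $\tilde\beta_i$, and (2) and (3) hold.

The abelian variety $B_0$ and its $r$ points are defined over $K_{G_0}$. Raynaud's uniformization is unique and commutes with extension of complete fields. Hence $E$, the image of $q$ in $E$, and the points $\tilde\beta_i$ are defined over the completion of $K_{G_0}$. So the value group of $K_{G_0}$ contains $Q_1,\dots,Q_{r+1}$, and its residue field is a field of definition for $(B',\beta'_1,\dots,\beta'_{r+1})$. Abhyankar's inequality gives
\[\trdeg_\Q K_{G_0}\geq(r+1)+\frac{n(n-1)}{2}+(r+1)(n-1)=\frac{n(n+1)}{2}+rn.\]
Therefore $G_0$ is generic.

Next, adjoin $2(r+n)$ variables to $L_0$ and give the resulting field the Gauss valuation. Use these variables as the coordinates of two forms in a basis of $(\Lie G')^\vee$. The forms give a generic pencil on $G_0$, and they reduce to a generic pencil on $G'$. By Remark~\ref{r:unique}, the triple so constructed becomes isomorphic to $(G,\alpha,\alpha')$ over a common algebraically closed extension. We obtain $L$ by extending the real valuation to that field and completing.
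\end{proof}

\section{Dual graphs}\label{s:graphs}

Throughout this section, $(T,f)$ is an essential curve in a generic semiabelian variety $G$ with a generic pencil. We extend scalars to a field $L$ as in Proposition~\ref{p:degeneration}, which does not change $d(T)$.

\subsection{The graph attached to a curve}

Let $Z\subset T(L)$ be a finite set containing the points where $f$ is not defined. Pulling back $E^{\an}\to B^{\an}$ gives a topological covering $\tilde T\to T^{\an}$ with deck group $q^\Z$. The map $f$ lifts to a map $\tilde f$ from $\tilde T$ to $\cG_L^{\an}$, defined away from the preimage of $Z$. Its composite with the projection to $E^{\an}$ is defined on all of $\tilde T$.

Choose a strictly semistable formal model of $T$ in which the points of $Z$ have distinct smooth specializations. The covering $\tilde T$ inherits a formal model. Semistable models are cofinal among formal models \cite{BL:stable}, so we may assume that $\tilde T\to\cB_L^{\an}$ extends to this formal model. Indeed, it is enough to arrange this on a quasi-compact fundamental domain, because $q$ acts on $\cB$ through an integral point.

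Let $\Sigma$ be the dual graph of the model of $T$, with one half-open edge, or {\em leg}, for each point of $Z$. We identify it with the skeleton of $T\setminus Z$ as in \cite{BPR}. Let $\tilde\Sigma\subset\tilde T$ be its preimage.

For a vertex $v$ of $\tilde\Sigma$, let $T_v$ be the corresponding component of the special fiber. Choose $c\in\Gm^{r+1}(L)$ with $\trop(c)=\trop\tilde f(v)$. The reduction of $c^{-1}\tilde f$ is a rational map
\[f_v\colon T_v\dashrightarrow G'.\]
If $f_v$ is nonconstant, then $T_v$ is a curve in $G'$, and we put $d_v=d(T_v)$. Otherwise we put $d_v=0$. Changing $c$, or translating $v$ by $q$, changes $f_v$ by a translation. So $d_v$ depends only on the image of $v$ in $\Sigma$. We call $v$ {\em essential} if $\bar f_v\colon T_v\to B'$ is nonconstant.

Each edge or leg $\varepsilon$ of $\tilde\Sigma$ corresponds to a closed point of the special fiber. We write $\rho(\varepsilon)\in B'(k)$ for its image.

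\begin{lemma}\label{l:slopes}
\ \begin{enumerate}
\item The map $\trop\circ\tilde f$ factors through the retraction onto $\tilde\Sigma$, and it is affine on each edge and leg. If $\varepsilon$ leaves $v$ at the point $x\in T_v(k)$, then its outgoing slope is $\ord_xf_v\in\Z^{r+1}$ and $\bar f_v(x)=\rho(\varepsilon)$.
\item The outgoing slopes at an inessential vertex sum to zero.
\item On the leg $\varepsilon$ of a point $\tilde p\in\tilde T(L)$, the height is constant and equal to $h(\tilde p)$. Moreover, $\rho(\varepsilon)=\rho(\tilde p)$.
\item The deck transformation $q$ adds $Q$ to $\trop\circ\tilde f$, and it adds $\beta'_{r+1}$ to $\rho$.
\item The height is nonconstant on some edge of $\tilde\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
The formal fiber over a closed point of the special fiber is an open disc or annulus, and it maps into a single residue class of $\cB$. Over a formal neighborhood of that class, $\cG\to\cB$ is trivial, so $\tilde f$ is given by $r+1$ meromorphic functions with no zeros or poles outside the preimage of $Z$. Assertion (1) is the slope formula \cite[Section~5]{BPR} for these functions. The same formula gives $\ord_xf_v=0$ if $x$ does not correspond to an edge or leg, so (2) follows from Lemma~\ref{l:orders}. The last of the $r+1$ functions is a unit at $\tilde p$, because the map to $E^{\an}$ is defined there. This proves (3), and (4) is immediate.

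Suppose that (5) fails. Then the height is constant modulo $Q_{r+1}\Z$ on $T(L)$. Since $B$ is simple, the sum map $T^N\to B$ is surjective for large $N$. So the homomorphism $B(L)\to\R/Q_{r+1}\Z$ induced by $h$ is constant. This is absurd, as it takes the value $Q_{r+1}/2$.
\end{proof}

\subsection{Superadditivity}

\begin{proposition}\label{p:superadditive}
We have $d(T)\geq\sum_v d_v$, where $v$ runs over the vertices of $\Sigma$.
\end{proposition}

\begin{proof}
Suppose that $f_v$ is nonconstant. On a smooth formal neighborhood of the generic point of $T_v$, the map $c^{-1}\tilde f$ is a morphism to the formal completion of $\cG$. The forms $f^*\alpha$ and $f^*\alpha'$ are therefore integral on this neighborhood, and they reduce to the pullbacks by $f_v$ of the generic pencil on $G'$. These reductions are nonzero by Lemma~\ref{l:subgroup}. Hence $\gamma$ reduces on $T_v$ to a function $\gamma_v$ of degree $d_v$.

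If $d_v>0$, then $\gamma\colon T^{\an}\to\P^{1,\an}$ sends $v$ to the Gauss point with local degree $d_v$. The local degrees over the Gauss point sum to $\deg\gamma$.
\end{proof}

\begin{definition}
A {\em corner} is an inessential vertex at which two outgoing slopes are linearly independent.
\end{definition}

By Lemma~\ref{l:orders}, every corner has $d_v\geq 1$.

\subsection{Pieces}

In this subsection, we assume $n\geq 2$. Then $B'$ is nonzero, and $\beta'_1,\dots,\beta'_{r+1}$ are linearly independent over $\Z$.

\begin{definition}
A {\em piece} is a connected component of the space obtained from $\tilde\Sigma$ by deleting the essential vertices. An {\em end} of a piece is a half-edge along which it approaches an essential vertex. A piece is {\em flat} if the height is constant on it.
\end{definition}

The function $\rho$ takes the same value on all edges and legs at an inessential vertex. So it has a constant value $\rho(P)$ on each piece $P$. An end of $P$ at $v$ is a point $x\in T_v(k)$ with $\bar f_v(x)=\rho(P)$.

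\begin{lemma}\label{l:pieces}
Every piece is finite and has at least one end. A piece that is not flat has two ends at vertices of different heights. There exists a piece that is not flat.
\end{lemma}

\begin{proof}
Since $\beta'_{r+1}$ has infinite order, no nontrivial deck transformation stabilizes a piece. Hence each piece maps injectively to $\Sigma$ and is finite.

Add an endpoint to $P$ for each of its ends. The height is constant on legs, and it is harmonic at inessential vertices by Lemma~\ref{l:slopes}(2). By the maximum principle, it is either constant on $P$ or attains both its maximum and its minimum at endpoints. This proves the second assertion, and the third is Lemma~\ref{l:slopes}(5). In particular, there is an essential vertex. A piece without ends would be a connected component of $\tilde\Sigma$ with no essential vertex. That is impossible, because every component surjects onto $\Sigma$.
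\end{proof}

\begin{corollary}\label{c:linear}
For any $n\geq 1$, an essential curve in a generic semiabelian variety of type $(r,n)$ and dimension $g=r+n\geq 2$ has $d(T)\geq g$.
\end{corollary}

\begin{proof}
If $n\geq 2$, there is an essential vertex $v$ by Lemma~\ref{l:pieces}, and $d(T)\geq d_v$. So we may assume $n=1$. Then $B'=0$, $r+1=g$, and all vertices are inessential.

Start along an edge in a direction in which the height increases. By Lemma~\ref{l:slopes}(2) and (3), we can always continue along another such edge. Since $\Sigma$ is finite, we find a simple cycle in $\Sigma$ along whose lift the height strictly increases. The total displacement of $\trop\circ\tilde f$ along the cycle is a nonzero multiple of $Q$. No proper rational subspace of $\R^g$ contains $Q$, so the slopes along the cycle span $\R^g$. Thus the cycle changes direction at no fewer than $g$ vertices. These are corners, and Proposition~\ref{p:superadditive} applies.
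\end{proof}

\part{Lower bounds}

\section{Marked curves}

\subsection{Propagation of markings}

\begin{definition}
A {\em marking} of size $e\geq 1$ on an essential curve $T$ in $G$ is a set of $e$ points of $T$ whose images in $B$ are distinct and lie in a single coset of $\Pi_G$.
\end{definition}

Any one point is a marking. Suppose that $n\geq 2$ and that $\{p_1,\dots,p_e\}$ is a marking. We carry out the construction of Section~\ref{s:graphs}, with $Z$ containing the marked points. Fix a lift to $\tilde\Sigma$ of each essential vertex of $\Sigma$, and use this lift to define $f_v$. An end of a piece $P$ at $q^jv$ then gives, after translation by $q^{-j}$, a point $x\in T_v(k)$ with
\begin{equation}\label{e:end}
\bar f_v(x)=\rho(P)-j\beta'_{r+1}.
\end{equation}

\begin{lemma}\label{l:separation}
There are pieces $P_1,\dots,P_e$ with the following properties:
\begin{enumerate}
\item the points $\rho(P_i)$ lie in a single coset of $\Pi_{G'}$, and they are distinct modulo $\Z\beta'_{r+1}$;
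\item the heights of the flat pieces among the $P_i$ are distinct modulo $\Z Q_{r+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition~\ref{p:degeneration}(3), we can lift the $p_i$ to points $\tilde p_i\in\tilde T(L)$ whose images in $E(L)$ have the form
\[y+\sum_{j=1}^r\lambda_{ij}\tilde\beta_j\]
for distinct vectors $\lambda_i\in\Z^r$. Let $P_i$ be the piece containing the leg of $\tilde p_i$. By Lemma~\ref{l:slopes}(3), we have $\rho(P_i)=\rho(y)+\sum_j\lambda_{ij}\beta'_j$, and the leg has height $h(y)+\sum_j\lambda_{ij}Q_j$. Both assertions follow, because $\beta'_1,\dots,\beta'_{r+1}$ and $Q_1,\dots,Q_{r+1}$ are linearly independent over $\Z$.
\end{proof}

\begin{proposition}\label{p:doubling}
Let $n\geq 2$, and let $T$ be an essential curve with a marking of size $e$.
\begin{enumerate}
\item There are $t\geq 1$ distinct essential vertices $v_1,\dots,v_t$ of $\Sigma$, and markings of sizes $e_1,\dots,e_t$ on the curves $T_{v_i}$ in $G'$, such that
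\[\sum_{i=1}^t(e_i+1)\geq 2e.\]
\item Either $\Sigma$ has at least two essential vertices, or it has one whose curve carries a marking of size $2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take the pieces of Lemma~\ref{l:separation}. Using Lemma~\ref{l:pieces}, choose one end of each flat piece, and choose two ends at different heights of each of the others. If $u$ of the pieces are flat, then we have chosen $2e-u$ ends. Let $v_1,\dots,v_t$ be the vertices of $\Sigma$ over which they occur.

We claim that the ends over $v_i$ give a marking of $T_{v_i}$. By \eqref{e:end}, their images in $B'$ lie in one coset of $\Pi_{G'}$. Ends of different pieces have different images by Lemma~\ref{l:separation}(1). Two ends of the same piece have different heights, so they occur at different lifts of $v_i$, and their images differ by a nonzero multiple of $\beta'_{r+1}$. This proves the claim.

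By Lemma~\ref{l:separation}(2), the chosen ends of different flat pieces lie over different vertices of $\Sigma$. Hence $u\leq t$, and $\sum e_i=2e-u\geq 2e-t$. This proves (1).

For (2), take any piece that is not flat, and two of its ends at different heights. Either they lie over different vertices of $\Sigma$, or they give a marking of size $2$ as above.
\end{proof}

\subsection{Marked points and the pencil degree}

The next result converts marked points into pencil degree. It is here that the torus accumulated in earlier degenerations is used.

\begin{proposition}\label{p:terminal}
Let $G$ be generic of type $(r,n)$ with $r\geq 2$ and $n\geq 2$, and let $g=r+n$. An essential curve with a marking of size $e$ satisfies $d(T)\geq\sqrt{2ge}$.
\end{proposition}

\begin{proof}
Let $s\geq 1$ and $c$ be the numbers of essential vertices and of corners in $\Sigma$. Let $D$ be the sum of the $d_v$ over the essential vertices. By Proposition~\ref{p:superadditive} and Corollary~\ref{c:linear},
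\[d(T)\geq D+c,\qquad D\geq gs.\]
We count the pieces $P_1,\dots,P_e$ of Lemma~\ref{l:separation}, whose images in $\Sigma$ are disjoint. As in the previous proof, at most $s$ of them are flat. At most $c$ of them contain a corner.

Let $P$ be one of the remaining pieces. Choose an oriented edge of $P$ along which the height increases, and let $m\in\Z^{r+1}$ be its slope. At each vertex of $P$, the outgoing slopes lie on one line and sum to zero. So we may prolong the edge in both directions to a path all of whose slopes are positive multiples of $m$. The path cannot enter a leg, since legs have constant height. As $P$ is finite, the path joins two essential vertices of $\tilde\Sigma$. The displacement of $\trop\circ\tilde f$ along it is a positive real multiple of $m$.

The vector $Q$ lies in no rational plane, because $r+1\geq 3$. This has two consequences. First, the endpoints of the path lie over distinct vertices $v,w$ of $\Sigma$, since otherwise a nonzero multiple of $Q$ would be parallel to $m$. Second, take two such paths with endpoints over the same pair $\{v,w\}$, and orient both from $v$ to $w$. Their displacements differ by a multiple of $Q$ that lies in the span of two integer vectors. This multiple must be zero, so the two paths have parallel slopes.

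By Lemmas~\ref{l:slopes}(1) and \ref{l:orders}(1), the paths attached to $\{v,w\}$ therefore end at distinct points of a single fiber of the nonconstant function $\gamma_v$. The same holds for $\gamma_w$. So there are at most $\min(d_v,d_w)\leq(d_v+d_w)/2$ of them. Summing over all pairs and using $D\geq gs\geq 2s$, we obtain
\[e\leq s+c+\frac{(s-1)D}{2}\leq c+\frac{sD}{2}\leq c+\frac{D^2}{2g}.\]
Finally, $d(T)^2\geq D^2+2cD\geq D^2+2gc\geq 2ge$.
\end{proof}

\subsection{The induction}

Define a nondecreasing function on the positive integers by
\[\psi(1)=\frac{1}{\sqrt2},\qquad\psi(e)=\sqrt{e-1}\quad\text{for }e\geq 2.\]

\begin{lemma}\label{l:numerical}
Let $e\geq 2$, and let $e_1,\dots,e_t$ be positive integers with $\sum(e_i+1)\geq 2e$. Then $\sum\psi(e_i)\geq\sqrt2\,\psi(e)$.
\end{lemma}

\begin{proof}
Squaring shows that $\psi(a)+\psi(b)\geq\sqrt{a+b}=\psi(a+b+1)$ unless $\{a,b\}=\{1,2\}$. Outside that case, replacing two terms $a,b$ by the single term $a+b+1$ preserves $\sum(e_i+1)$ and does not increase $\sum\psi(e_i)$. Among any three terms, there are two to which this applies. So we may assume that $t=1$, or that $t=2$ and $\{e_1,e_2\}=\{1,2\}$. In the first case, $\psi(e_1)\geq\psi(2e-1)=\sqrt2\,\psi(e)$. In the second, $e=2$ and $\psi(1)+\psi(2)\geq\sqrt2$.
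\end{proof}

\begin{theorem}\label{t:marked}
Let $G$ be generic of type $(r,n)$ with $n\geq 2$ and $g=r+n\geq 4$. An essential curve $T$ in $G$ with a marking of size $e$ satisfies
\[d(T)\geq\sqrt{g\,2^{n-1}}\;\psi(e).\]
Consequently, Theorem~\ref{t:curves} holds.
\end{theorem}

\begin{proof}
We fix $g$ and induct on $n$, proving the statement over all algebraically closed fields at once. For $n=2$, it follows from Proposition~\ref{p:terminal}, as $\psi(e)\leq\sqrt e$.

Let $n\geq 3$. The limit $G'$ is generic of dimension $g$, with abelian quotient of dimension $n-1$. We claim that there are distinct essential vertices $v_1,\dots,v_t$, whose curves have markings of sizes $e_1,\dots,e_t$, such that
\[\sum_i\psi(e_i)\geq\sqrt2\,\psi(e).\]
For $e\geq 2$, this follows from Proposition~\ref{p:doubling}(1) and Lemma~\ref{l:numerical}. For $e=1$, it follows from Proposition~\ref{p:doubling}(2), because both $2\psi(1)$ and $\psi(2)$ are at least $\sqrt2\,\psi(1)=1$. Now Proposition~\ref{p:superadditive} and the inductive hypothesis give
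\[d(T)\geq\sum_i d(T_{v_i})\geq\sqrt{g\,2^{n-2}}\sum_i\psi(e_i)\geq\sqrt{g\,2^{n-1}}\;\psi(e).\]

For $g\geq 4$, Theorem~\ref{t:curves} is the case $e=1$. For $g\leq 3$, we have $2^{n-2}\leq g$, and it follows from Corollary~\ref{c:linear}.
\end{proof}

\section{Gauss degrees}\label{s:gauss}

\subsection{Polar curves}

Let $A$ be a simple complex abelian variety of dimension $g$, and let $X\subset A$ be an irreducible closed subvariety of dimension $m$ with $0<m<g$. The following is well known; see \cite{Weissauer,CK}.

\begin{lemma}\label{l:dominant}
The Gauss map $\Lambda_X\to\Omega$ is dominant.
\end{lemma}

\begin{proof}
Both varieties have dimension $g$. If the map is not dominant, then the fiber through a general point $(x,\xi)$ of $\Lambda_X$ contains a curve through that point. The form $\xi$ is nonzero, and it vanishes on the image of this curve in $A$. Then it vanishes on the abelian subvariety that the curve generates, which is $A$. This is a contradiction.
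\end{proof}

Let $K\supset\C$ be algebraically closed, and let $\alpha,\alpha'\in\Omega\otimes K$ be forms whose $2g$ coordinates are algebraically independent over $\C$.

\begin{proposition}\label{p:polar}
There are a smooth connected projective curve $T$ over $K$ and a nonconstant morphism $f\colon T\to X_K$ such that $f^*\alpha'\neq 0$ and
\[\deg\left(f^*\alpha/f^*\alpha'\right)\leq\gdeg(X).\]
\end{proposition}

\begin{proof}
Let $z$ be an indeterminate. The form $\xi=\alpha-z\alpha'$ is a $K(z)$-point of $\Omega$ lying over its generic point. By Lemma~\ref{l:dominant}, the fiber of $\Lambda_X$ over $\xi$ is the spectrum of a nonzero \'etale $K(z)$-algebra of degree $\gdeg(X)$. Choose one of its field factors. This is the function field of a curve $T$ over $K$, on which $z$ has degree at most $\gdeg(X)$.

We obtain a morphism $f\colon T\to X_K$. The generic point of $T$ maps to the generic point of the complex variety $X$, and $\xi$ is conormal to $X$ there. Therefore
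\[f^*\alpha=z\,f^*\alpha'\]
as rational $1$-forms on $T$ over $K$.

Suppose that $f$ is constant, with value $x\in X(K)$. The conormal space at $x$ has dimension $g-m$ and is defined over $\C(x)$. It contains $\alpha-z\alpha'$, and hence it contains both $\alpha$ and $\alpha'$. So the coordinates of $\alpha$ and $\alpha'$ generate a field of transcendence degree at most $m+2(g-m)<2g$ over $\C$, a contradiction.

Thus $f$ is nonconstant. Since $A$ is simple, $f^*\alpha'\neq 0$, and the ratio of the two forms is $z$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Choose an isogeny $A\to G$ onto a principally polarized abelian variety that is generic of type $(0,g)$. The isogeny identifies the invariant forms on $A$ and on $G$. Since $K_G\subseteq\C$, the forms $\alpha,\alpha'$ above give a generic pencil on $G_K$. Composing the map of Proposition~\ref{p:polar} with the isogeny, we get an essential curve $T$ in $G_K$ with $d(T)\leq\gdeg(X)$. Theorem~\ref{t:curves} with $n=g$ gives $d(T)\geq\sqrt{g\,2^{g-2}}$.
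\end{proof}

\begin{example}
Let $X$ be a curve of geometric genus $g_X$. A general $1$-form has $2g_X-2$ zeros on the normalization, so $\gdeg(X)\leq 2g_X-2$. Theorem~\ref{t:main} thus contains the bound $g_X\geq 1+\sqrt{g\,2^{g-4}}$, which exceeds Pirola's for large $g$. The theorem is stronger than this genus bound even for curves, since cusps lower the Gauss degree.
\end{example}

\begin{remark}
We do not know whether the least Gauss degree grows exponentially or factorially in $g$. The theta divisor shows that it is at most $g!$.
\end{remark}

\section{Euler characteristics}\label{s:euler}

Let $A$ be very general of dimension $g\geq 2$, and let $N_g=\sqrt{g\,2^{g-2}}$.

\subsection{Perverse sheaves}

\begin{proposition}\label{p:perverse}
A perverse sheaf $P$ on $A$ with $\chi(A,P)<N_g$ has locally constant cohomology sheaves outside a finite set.
\end{proposition}

\begin{proof}
All terms of \eqref{e:index} are nonnegative. By Theorem~\ref{t:main}, the characteristic cycle of $P$ can involve only the zero section and the conormal spaces of finitely many points. The support of the characteristic cycle of a perverse sheaf is its microsupport. So, away from these points, the microsupport of $P$ lies in the zero section, and the cohomology sheaves are locally constant \cite[Proposition~5.4.5]{KS}.
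\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}(1) and (2)]
Let $P$ be simple with $\chi(A,P)<N_g$, and let $U$ be the complement of the finite set in Proposition~\ref{p:perverse}. If $P|_U=0$, then $P$ is a skyscraper sheaf. Otherwise, $P$ is the intermediate extension of an irreducible local system on $U$. Because $g\geq 2$, we have $\pi_1(U)=\pi_1(A)$, and this group is abelian. So the local system has rank one and extends to $A$. This proves (1).

By \cite{KW:vanishing}, each irreducible representation of the Tannakian group corresponds to a simple perverse sheaf whose Euler characteristic is positive and equal to the dimension of the representation. A simple skyscraper sheaf has Euler characteristic $1$, and a local system has Euler characteristic $0$. So the first assertion of (2) follows from (1). An exceptional simple group has a nontrivial irreducible representation of dimension at most $248$, and $N_g>248$ for $g\geq 15$.
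\end{proof}

\subsection{Varieties mapping to $A$}

\begin{proof}[Proof of Corollary~\ref{c:main}(3) and (4)]
Let $Y$ be smooth, connected and projective of dimension $m>0$, and let $a\colon Y\to A$ be semismall. Then $P=Ra_*\C[m]$ is perverse, and $\chi(A,P)=(-1)^m\chi_{\mathrm{top}}(Y)$. If this number is less than $N_g$, then Proposition~\ref{p:perverse} shows that $Ra_*\C$ is locally constant outside a finite set. Since $a(Y)$ is infinite, $a$ must be surjective. If $a$ is also finite, then its fibers have constant cardinality outside a finite set, so it is \'etale by purity of the branch locus. This proves (3).

For (4), note that $A$ contains no rational curves. We may therefore replace $S$ by its minimal model without changing $\chi(\cO_S)$ or the image in $A$. The surface is not ruled, so $K_S^2\geq 0$. The map $S\to A$ is generically finite onto its image, hence semismall, and it is not surjective because $g\geq 3$. By the previous paragraph, $c_2(S)\geq N_g$. Noether's formula gives
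\[12\,\chi(\cO_S)=K_S^2+c_2(S)\geq N_g.\qedhere\]
\end{proof}

\end{document}
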